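\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{A bounded odd power of every convex form is a sum of squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Convex forms need not be sums of squares. We show that this failure is bounded in terms of the number of variables alone: for each $n$ there is an integer $k(n)$ such that $p^k$ is a sum of squares for every convex form $p$ in $n$ variables, of any degree, and every $k\geq k(n)$. There is no such bound for positive definite forms, even for ternary sextics. More generally, the multiplier $p^k$ certifies the minimum on $\{p=1\}$ of any form of the same degree as $p$ up to a relative error $C_n/k^2$, where $C_n$ depends neither on $p$ nor on its degree. The proof shows that convexity makes $p$ small at non-real points, and uses $L^2$ extension and division theorems to turn this into an exact identity.
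\end{abstract}

\section{Introduction}

A \emph{form} is a homogeneous polynomial, with real coefficients unless we say otherwise. Convex forms of even degree are nonnegative, and in 2007 Parrilo asked whether they are sums of squares. They are in the cases covered by Hilbert's theorem~\cite{Hil88}, and El Khadir~\cite{EK20} added the case of quaternary quartics. In general they are not. Blekherman~\cite{Ble09} proved this by comparing volumes, and Saunderson~\cite{Sau21} gave an explicit quartic counterexample in $272$ variables.

These results leave open whether convexity guarantees some other certificate of nonnegativity whose complexity is under control. A natural candidate is an identity $p^{2j+1}=\sum_i q_i^2$, which writes $p$ as a sum of squares of rational functions with denominator $p^j$. By a theorem of Scheiderer~\cite{Sch12}, every positive definite form satisfies such an identity for some $j$. Nothing bounds $j$, however. No odd power of the Motzkin form is a sum of squares, so positive definite ternary sextics close to it need arbitrarily large exponents; see Blekherman, Kozhasov and Reznick~\cite{BKR24}, and~\cite{BBK26} for later developments.

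Our main result is that, for convex forms, the exponent is bounded independently of both the form and its degree.

\begin{theorem}\label{thm:main}
For every $n$ there is an integer $k(n)$ with the following property. If $p$ is a convex form in $n$ variables, of any degree $2d$, then $p^k$ is a sum of squares for every $k\geq k(n)$.
\end{theorem}

So Parrilo's question has a positive answer up to a power that depends only on $n$. In particular, Hilbert's seventeenth problem for convex forms is solved by a denominator that is known in advance and whose degree is linear in $d$. The substance of the theorem is the independence of $d$, since in a fixed degree the positive definite convex forms make up a compact family modulo linear changes of variables.

\paragraph{Optimizing forms on the unit sphere of a polynomial norm}
If $p$ is convex and positive definite, then $p^{1/2d}$ is a norm~\cite{AdKH19}. For a form $f$ of degree $2d$, let $f_{\min}$ and $f_{\max}$ be the extreme values of $f$ on $\{p=1\}$. Any $\gamma$ for which $p^k(f-\gamma p)$ is a sum of squares is a lower bound on $f_{\min}$, and the best such $\gamma$ is the value of a semidefinite program.

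\begin{theorem}\label{thm:rate}
For every $n$ there is a constant $C_n$ with the following property. Let $p$ and $f$ be forms of the same degree in $n$ variables, with $p$ convex and positive definite. If $k\geq C_n$, then
\[
p^k(f-\gamma p)\ \text{ is a sum of squares for }\ \gamma=f_{\min}-\frac{C_n}{k^2}\,(f_{\max}-f_{\min}).
\]
\end{theorem}

When $p$ is a power of the Euclidean norm, results of this kind are due to Reznick~\cite{Rez95} and, with a quadratic rate, to Fang and Fawzi~\cite{FF21}. Their arguments rest on rotational symmetry. For general positive definite $p$, convergence follows from~\cite{Sch12}, and we refer to~\cite{TB26} for recent work on degree bounds. What is new in Theorem~\ref{thm:rate} is that a single constant serves for all polynomial norms of all degrees, although these are dense among all norms. Uniformity over norms also occurs in Colbrook's recent work~\cite{Col26}, which concerns approximation by forms, whereas we need exact identities.

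Both theorems will follow quickly from the next statement.

\begin{proposition}\label{prop:core}
For every $n\geq2$ there are $k_0$ and $\delta>0$ such that $p^k(p+\delta e)$ is a sum of squares whenever $k\geq k_0$, $p$ is a convex positive definite form in $n$ variables, and $e$ is a form of the same degree with $|e|\leq p$ on $\RR^n$.
\end{proposition}

\paragraph{The argument}
Forms bounded by $p$ on $\RR^n$ are bounded on $\CC^n$ by an explicit function $\Psi^{2d}$. We attach to each $z\in\CC^n$ a height $t(z)$, which measures its distance from the real points at the resolution of forms of degree $d$. The proof has three main steps.
\begin{enumerate}
\item A convex form stays below its own majorant: $|p|\leq(1+t)^{-c}\,\Psi^{2d}$. A high power of $p$ therefore decays like a high power of the height.
\item There is a tuple $g$ of forms for which $\sum|g_i|^2$ is within a power of the height of $\Psi^{2d}$, while $\sum g_i^2$ is much smaller than $\sum|g_i|^2$ at large height.
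\item Any form that is small compared with a power of $\sum|g_i|^2$ can be absorbed by a sum of squares. The loss is a fixed power of the height, and does not otherwise involve $d$.
\end{enumerate}
The use of complex $L^2$ methods for sums of squares goes back to Quillen~\cite{Qui68} and to Catlin and D'Angelo~\cite{CD99} in the Hermitian setting. Skoda's division theorem, which drives the third step, was used for degree bounds by Brownawell~\cite{Bro87}.

Section~\ref{sec:convexity} develops the consequences of convexity, including the first step. Section~\ref{sec:background} records the tools that we quote. Section~\ref{sec:sos} contains the other two steps and the proofs of the main results. Section~\ref{sec:discussion} lists questions that remain open.

\section{Convexity and growth in the complex domain}\label{sec:convexity}

Let $n\geq2$, let $p$ be a convex positive definite form of degree $2d$, and let $h=p^{1/2d}$. By John's theorem we may choose coordinates in which $|x|\leq h(x)\leq\sqrt n\,|x|$. Until Section~\ref{sec:proofs} we assume that $d\geq d_0$, where $d_0$ is large in terms of $n$.

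The letters $c$ and $C$ denote positive constants that depend only on $n$ and may change from line to line. We write $X\lesssim Y$ for $X\leq CY$, and $X\approx Y$ if also $Y\lesssim X$. We abbreviate plurisubharmonic to psh.

Let $\Sp=\{h=1\}$. For $x\in\Sp$ let $\xi_x$ be the differential of $h$ at $x$, so that $\xi_x(x)=1$ and $|\xi_x|\leq h$ on $\RR^n$. Let $T_x=\ker\xi_x\subset\RR^n$, let $T_x^\CC$ be its complexification, and let $\pi_xz=z-\xi_x(z)x$.

\subsection{The majorant}

For $z\in\CC^n\setminus\{0\}$ define
\[
\Phi(z)=\log2+\frac1{2\pi}\int_0^{2\pi}\log h(\re e^{i\theta}z)\,d\theta,\qquad \Psi=e^\Phi,\qquad
\Psi_0(z)=\max_\theta h(\re e^{i\theta}z)=\max_{x\in\Sp}|\xi_x(z)|.
\]
These functions are continuous and invariant under conjugation, and $\Psi(\lambda z)=|\lambda|\Psi(z)$. The mean of $\log|\cos\theta|$ is $-\log2$, so $\Psi=h$ on $\RR^n$ and $\Psi_0\leq\Psi\leq2\Psi_0$. With $d\omega(s)=ds/\pi(1+s^2)$, the substitution $s=-\tan\theta$ gives
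\begin{equation}\label{eq:poisson}
\Phi(a+ib)=\int_\RR\log h(a+sb)\,d\omega(s)\qquad(a,b\in\RR^n).
\end{equation}
Hence, for independent $a$ and $b$, the function $\zeta\mapsto\Phi(a+\zeta b)$ is harmonic in the upper half-plane: it is the Poisson integral of its boundary values.

For $z=a+ib$, let $\omega_z$ be the distribution of the line $\RR(a+sb)$ when $s$ has law $\omega$. It does not change when $z$ is multiplied by a nonzero complex number. If $q$ is a tuple of complex forms of degree $j$, then subharmonicity in the half-plane gives
\begin{equation}\label{eq:BW}
\log\frac{|q(z)|}{\Psi(z)^j}\leq\int\log\frac{|q|}{h^j}\,d\omega_z .
\end{equation}
In particular, $|q|\leq h^j$ on $\RR^n$ implies $|q|\leq\Psi^j$ on $\CC^n$.

For $n=2$, formula~\eqref{eq:poisson} is Baran's expression for Siciak's homogeneous extremal function~\cite{Bar99}. The use of Brunn's theorem in the next proof is the mechanism by which Kalton, Koldobsky, Yaskin and Yaskina~\cite{KKYY07} embed three-dimensional normed spaces in $L_0$. We make no claim of novelty for this lemma.

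\begin{lemma}\label{lem:psh}
The function $\Phi$ is psh on $\CC^n$.
\end{lemma}

\begin{proof}
Put $h_\varepsilon=(p+\varepsilon)^{1/2d}$ and $z_\theta=\re e^{i\theta}z$. Replacing $h$ by $h_\varepsilon$ gives smooth functions that decrease to $\Phi$. Their Levi form at $z$ in the direction $w_1+iw_2$ is the mean of $\frac14(\partial_{w_1}^2+\partial_{w_2}^2)\log h_\varepsilon(z_\theta)$. So it is enough to show that $\int\partial_w^2\log h_\varepsilon(z_\theta)\,d\theta\geq0$ for real $w$.

Let $A(s)$ be the area of
\[
\{\eta\in\CC:\ p(\re(\eta z)+sw)+\varepsilon|\eta|^{2d}\leq1\}.
\]
These sets are parallel sections of a symmetric convex set, so $A$ is largest at $s=0$ by Brunn's theorem. For small $s$ we have $A(s)=\frac12\int r^2\,d\theta$, where $r=r(\theta,s)$ solves $r\,G(s/r)=1$ with $G(y)=h_\varepsilon(z_\theta+yw)$. The quantity $y=s/r$ satisfies $y=sG(y)$, so $y'=G$ and $y''=2GG'$ at $s=0$. Since $r^2=G(y)^{-2}$, we find $(r^2)''=-2(\log G)''$ at $s=0$. Therefore $\int\partial_w^2\log h_\varepsilon(z_\theta)\,d\theta=-A''(0)\geq0$.
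\end{proof}

The \emph{height} of $z$ is
\[
t(z)=d\log\bigl(\Psi(z)/\Psi_0(z)\bigr)\in[0,d\log2].
\]
Choosing the phase that attains $\Psi_0(z)$, we see that $z$ is a complex multiple of some $y+iv$ with $y\in\Sp$, $v\in T_y$, $h(v)\leq1$ and $\Psi_0(y+iv)=1$. We call $y$ a \emph{foot} of $z$. Then $t(z)=d\,\Phi(y+iv)$.

\subsection{The local scale}

For $x\in\Sp$, $v\in T_x$ and $w\in T_x^\CC$ put
\[
u_x(w)=d\,\Phi(x+w),\qquad \tau_x(v)=u_x(iv),\qquad \tau_x(w)=\tau_x(\re w)+\tau_x(\im w).
\]
Since $h\geq1$ on $x+T_x$, these functions are nonnegative. Also $\tau_x$ is even.

\begin{lemma}\label{lem:tau}
Fix $x\in\Sp$ and omit the subscripts. Let $v,v'\in T_x$, $w,w'\in T_x^\CC$ and $0<\lambda\leq1$.
\begin{enumerate}
\item[(a)] $u(v'+i\lambda v)\geq\lambda u(v'+iv)$, and $\lambda\tau(v)\leq\tau(\lambda v)\leq\tau(v)$.
\item[(b)] $\tau(\zeta w+w')\lesssim\tau(w)+\tau(w')$ for complex $\zeta$ with $|\zeta|\lesssim1$.
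\item[(c)] $u(w)\lesssim\tau(w)\lesssim\max_{|\zeta|=1}u(\zeta w)$, and $\tau(\im w)\leq2u(w)+8\tau(\re w)$.
\item[(d)] $d\min(|v|,1)\lesssim\tau(v)\lesssim d|v|^{1/2}$.
\item[(e)] $\tau(\lambda v)\leq\lambda^{c_0}\tau(v)$ if $|v|\leq1$, where $c_0\in(0,1]$ depends only on $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $\lambda/(\lambda^2+s^2)\geq\lambda/(1+s^2)$ and $h(x+sv)$ is nondecreasing for $s\geq0$. This monotonicity also gives $d\log h(x+v)\leq4\tau(v)$.

Convexity and the bound $h\geq1$ on $x+T_x$ imply
\[
\log h\bigl(x+\tfrac12(v+v')\bigr)\leq\log h(x+v)+\log h(x+v').
\]
Integrating and using (a) gives $\tau(v+v')\leq2\tau(v)+2\tau(v')$, and (b) follows. In the same way,
\[
u(w)\leq d\log h(x+2\re w)+\tau(2\im w),\qquad \tau(\im w)\leq2u(w)+2d\log h(x-\re w).
\]
The last term is at most $8\tau(\re w)$. It is also at most $2u(-w)$, because $\Psi\geq\Psi_0$. Applying these bounds to $w$ and $iw$ proves (c).

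Let $X(s)=h(x+sv)-1$. Then $X(s)\leq|s|h(v)$, and $X(s)\geq1$ for $|s|\geq3/|v|$. This proves (d). For (e), convexity gives $sX'\geq X$, so the derivative of $\tau(\lambda v)$ at $\lambda=1$ is at least $J=d\int X/(1+X)\,d\omega$. We have $J\gtrsim d|v|$ and
\[
\tau(v)\leq2J+d\int_{X>1}\log(1+X)\,d\omega\leq2J+Cd|v|.
\]
So the derivative is at least $c_0\tau(v)$. Apply this to each $\lambda v$ and integrate.
\end{proof}

Let $1\leq R\leq cd$. By (a), (b) and Carath\'eodory's theorem, $\tau_x\lesssim R$ on the convex hull of $\{v\in T_x:\tau_x(v)\leq R\}$. The John ellipsoid of this hull defines a Euclidean norm $|\cdot|_{x,R}$ on $T_x$, which we extend to a Hermitian norm on $T_x^\CC$. On its unit sphere $\tau_x\approx R$. Lemma~\ref{lem:tau} then gives $|w|\lesssim(R/d)|w|_{x,R}$ and
\begin{equation}\label{eq:ell}
R\min\bigl(|w|_{x,R},|w|_{x,R}^{c_0}\bigr)\lesssim\tau_x(w)\lesssim R\,(1+|w|_{x,R}),
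\end{equation}
where the first inequality is asserted for $|w|\leq1$. We extend the norm with $R=1$ to $\CC^n$ by
\[
|z|_x^2=d^2|\xi_x(z)|^2+|\pi_xz|_{x,1}^2 .
\]
By (d), $d|z|\lesssim|z|_x\lesssim d^2|z|$.

Next we define a distance from $x\in\Sp$ to $z\in\CC^n\setminus\{0\}$. If $z$ is a multiple of $x+w$ with $w\in T_x^\CC$, put
\[
D(x,z)=1+\min(\tau_x(w),d).
\]
If $\xi_x(z)=0$, put $D(x,z)=1+d$. By (d), $D(x,z)\approx d$ unless $|w|$ is small. Treating the cases $|w|\leq1$ and $|w|>1$ separately, we get
\begin{equation}\label{eq:wD}
1+|w|_x\lesssim D(x,z)^C(1+|w|).
\end{equation}

\begin{lemma}\label{lem:D}
Let $x,y\in\Sp$, $z\in\CC^n\setminus\{0\}$ and $z'\in\CC^n$.
\begin{enumerate}
\item[(a)] $D(y,z)\lesssim D(x,y)+D(x,z)$. In particular $D(y,x)\approx D(x,y)$.
\item[(b)] $t(z)\lesssim D(x,z)$, and $D(y,z)=1+t(z)$ if $y$ is a foot of $z$.
\item[(c)] If $|z'|_x\leq|z|$, then $D(x,z+z')\approx D(x,z)$.
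\item[(d)] $|z'|_y\lesssim D(x,y)^C|z'|_x$ and $\min_\pm|y\pm x|_x\lesssim D(x,y)^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $R=D(x,y)+D(x,z)$. We may assume that $R\leq cd$ and, changing the sign of $y$ if necessary, that $y=(x+w_0)/h_0$ with $h_0=h(x+w_0)\geq1$. Let $z$ be a multiple of $x+w_1$. Then $|w_0|,|w_1|\lesssim R/d$. Put
\[
z(\zeta)=x+w_0+\zeta(w_1-w_0),\qquad \alpha=\xi_y(w_1-w_0)/h_0,\qquad w'=\pi_y(w_1-w_0)/h_0 .
\]
Then $|\alpha|\lesssim R/d$ and
\[
z(\zeta)=h_0(1+\alpha\zeta)\Bigl(y+\frac{\zeta}{1+\alpha\zeta}\,w'\Bigr).
\]
For $|\zeta|\leq2$ we have $d\,\Phi(z(\zeta))\lesssim R$ and $d\log|h_0(1+\alpha\zeta)|\geq-CR$. So $u_y(\zeta'w')\lesssim R$ for $|\zeta'|=1$, and $\tau_y(w')\lesssim R$ by Lemma~\ref{lem:tau}(c). Taking $\zeta=1$ proves the claim.

(b) We have $t(x+w)\leq u_x(w)$, because $\Psi_0\geq|\xi_x|$. The second assertion is the definition.

(c) We have $|z+z'|\approx|z|$, so by symmetry it suffices to prove the upper bound when $D(x,z)\leq cd$. Normalize $z=x+w$. Then $z+z'$ is a multiple of $x+(w+\pi_xz')/(1+\xi_x(z'))$, where $|\xi_x(z')|\lesssim1/d$ and $\tau_x(\pi_xz')\lesssim1$. Apply Lemma~\ref{lem:tau}(b).

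(d) Both bounds are trivial if $D(x,y)\geq cd$. Otherwise the second follows from~\eqref{eq:wD}. For the first, let $|z'|_x=|y|$. By (c) and (a), $D(y,y+z')\lesssim D(x,y)$. Hence $\tau_y(\pi_yz')\lesssim D(x,y)$, and $|\pi_yz'|_y\lesssim D(x,y)^C$ by~\eqref{eq:ell}. Finally $d|\xi_y(z')|\lesssim1$.
\end{proof}

Choose a maximal set $\cA\subset\Sp$ such that $\min_\pm|a\pm b|_a\geq1$ for all distinct $a,b\in\cA$. It is finite. By maximality and Lemma~\ref{lem:D},
\begin{equation}\label{eq:net}
\text{for every $z\neq0$ there is $a\in\cA$ with }D(a,z)\lesssim1+t(z).
\end{equation}
Let $y\in\Sp$. Up to sign, the points $a\in\cA$ with $D(a,y)\leq R$ lie in a ball of radius $CR^C$ for $|\cdot|_y$, and are $cR^{-C}$-separated in that norm. So there are at most $CR^C$ of them.

Let $\mu$ be the uniform probability measure on the unit sphere of $\CC^n$. We only integrate functions that are invariant under complex scaling. In the chart $w\mapsto x+w$ we have $d\mu\approx(1+|w|^2)^{-n}dw$, where $dw$ is Lebesgue measure. Let $V_x$ be the Lebesgue measure of $\{w\in T_x^\CC:|w|_x\leq1\}$. Comparing the unit balls of $|\cdot|_x$ and $|\cdot|_y$ in $\CC^n$ gives $V_y\lesssim D(x,y)^CV_x$. Also $\mu\{D(x,\cdot)\leq R\}\lesssim R^CV_x$, by~\eqref{eq:wD} if $R\leq cd$, and because $V_x\gtrsim d^{-C}$ otherwise. Hence we can fix $C_1$ such that
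\begin{equation}\label{eq:sum}
\sum_{a\in\cA}D(a,y)^{-C_1}\lesssim1\quad(y\in\Sp),\qquad\int D(x,z)^{-C_1}d\mu(z)\lesssim V_x .
\end{equation}

Since $0\leq u_y(w)\lesssim1$ for $|w|_y\leq1$, the mean value inequality gives
\begin{equation}\label{eq:mean}
|q(y)|^2\lesssim\frac{1}{\lambda^{2n-2}V_y}\int_{\{y+w:\ w\in T_y^\CC,\ |w|_y\leq\lambda\}}|q|^2\,\Psi^{-2jd}\,d\mu
\end{equation}
for $y\in\Sp$, $0<\lambda\leq1$ and complex forms $q$ of degree $jd$ with $j\lesssim1$.

\subsection{A convex form stays below its majorant}

Let $\beta=|p|/\Psi^{2d}$. By~\eqref{eq:BW}, $\beta\leq1$.

\begin{proposition}\label{prop:decay}
There are $c_1,t_1>0$, depending only on $n$, such that $\beta\leq(1+t)^{-c_1}$ everywhere and $\beta\geq e^{-3t}$ where $t\leq t_1$.
\end{proposition}

\begin{proof}
Write $z=y+iv$, where $y$ is a foot, and let $t=t(z)$. On the ball $|w|_y\leq1$ in $T_y^\CC$, the function $p(y+w)$ is bounded by a constant. At $w=0$ it has value $1$ and vanishing differential. So $p(y+w)=1+O(|w|_y^2)$. For small $t$ we have $|v|_y\lesssim t$, and therefore $\beta(z)=e^{-2t}(1+O(t^2))$. Thus $e^{-3t}\leq\beta\leq e^{-t}$ for $t\leq t_1$.

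On the half-plane $\{y+\zeta v:\im\zeta>0\}$ the function $\log\beta$ is subharmonic, and the height tends to $0$ at the boundary and at infinity. By the maximum principle, $\beta\leq e^{-t_1}$ wherever $t\geq t_1$. It remains to show that $\beta(z)\lesssim t^{-c}$ for large $t$.

Put $\rho=h(v)\leq1$, $H(s)=h(y+sv)$ and $F=d\log H$. Then $d\rho\lesssim t$. The function $H$ is convex, with $H\geq1$ and $|H'|\leq\rho$. Write $p(y+sv)=|O(s)|^2$ for real $s$, where the polynomial $O$ has degree $d$ and no zeros in the closed upper half-plane. There $\log|O(\zeta)|=d\,\Phi(y+\zeta v)$. So $b(\zeta)=p(y+\zeta v)/O(\zeta)^2$ is a Blaschke product, and $\beta(z)=|b(i)|$. On the real line write $b=e^{i\vartheta}$. Then $O'/O=F'-i\vartheta'/2$. We show that the phase $\vartheta$ moves quickly and regularly.

\emph{Regularity.} Both the supremum and the total variation of $F'=dH'/H$ are $\lesssim d\rho\lesssim t$. Hence $\|F'(\cdot+\Delta)-F'\|_2\lesssim t\Delta^{1/2}$ for $\Delta>0$, where the norm is that of $L^2(\RR)$. Since $O'/O$ lies in the Hardy space $H^2$, the same holds for its imaginary part:
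\begin{equation}\label{eq:reg}
\|\vartheta'(\cdot+\Delta)-\vartheta'\|_2\lesssim t\Delta^{1/2}.
\end{equation}

\emph{Speed.} We claim that $\vartheta'(s)\gtrsim t$ for $|s|\leq1$. Put
\[
U(\sigma)=F(s+\sigma)-d\log|H(s)+H'(s)\sigma| .
\]
The affine function here is the restriction of some $\xi_x$, so $U\geq0$. Also $U$ vanishes to second order at $0$. Its Poisson integral is $\log|O(s+\zeta)|-d\log|H(s)+H'(s)\zeta|$, and the normal derivative at $0$ gives
\[
\vartheta'(s)=\frac2\pi\int_\RR U(\sigma)\,\frac{d\sigma}{\sigma^2}.
\]
If $|H'(s)|\leq\rho/2$, then $U\gtrsim d$ for $|\sigma|\geq20/\rho$. Otherwise the affine function has a zero with $|\sigma|\leq4/\rho$, and $U\geq d\log2$ on an interval of length $1/\rho$ around that zero. In both cases $\vartheta'(s)\gtrsim d\rho$. On the other hand, for $|\sigma|\leq1/\rho$,
\[
U(\sigma)+U(-\sigma)\geq F(s+\sigma)+F(s-\sigma)-2F(s)\geq F(\sigma)+F(-\sigma)-Cd\rho .
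\]
The ranges $|\sigma|\leq2$ and $|\sigma|\geq1/\rho$ contribute $O(d\rho)$ to $t=\int F\,d\omega$. Integrating over the remaining range gives $\vartheta'(s)\geq ct-Cd\rho$. The two lower bounds together prove the claim.

\emph{Cancellation.} Let $\alpha(s)$ be the average of $\vartheta'$ over $[s,s+1/t]$. Then $\alpha\gtrsim t$ on $I=[-\frac12,\frac12]$. By~\eqref{eq:reg}, $\|\alpha-\vartheta'\|_2\lesssim t^{1/2}$ and $\|\alpha'\|_2\lesssim t^{3/2}$. Let $\eta=t^{-1/4}$ and $|s_0|\leq\frac14$, and let $\kappa$ be the Poisson kernel of the point $s_0+i\eta$. Its mass outside $I$ is $O(\eta)$, and
\[
\int_I\kappa e^{i\vartheta}=\int_I\kappa e^{i\vartheta}\,\frac{\alpha-\vartheta'}{\alpha}+\int_I\frac{\kappa}{i\alpha}\,(e^{i\vartheta})' .
\]
We have $\|\kappa\|_2\lesssim\eta^{-1/2}$ and $\|\kappa\|_\infty+\|\kappa'\|_1\lesssim\eta^{-1}$. By the Cauchy--Schwarz inequality and an integration by parts, both integrals on the right are $O(t^{-3/8})$. So $|b(s_0+i\eta)|\lesssim t^{-1/4}$ for $|s_0|\leq\frac14$. In the half-plane $\im\zeta>\eta$, this segment has harmonic measure at least $c$ as seen from $i$. Since $|b|\leq1$, we conclude that $|b(i)|\lesssim t^{-c}$.
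\end{proof}

\section{Background on duality and $L^2$ estimates}\label{sec:background}

\paragraph{Sums of squares}
A \emph{system} of degree $j$ is a finite tuple $g=(g_i)$ of real forms of degree $j$. We write
\[
g\cdot g=\sum_ig_i^2,\qquad|g(z)|^2=\sum_i|g_i(z)|^2 .
\]
These agree on $\RR^n$, and $|g\cdot g|\leq|g|^2$ on $\CC^n$. For a complex form $q$, let $\bar q$ have the conjugate coefficients, so that $q\bar q$ is a sum of two real squares.

A linear functional $\ell$ on forms of a given even degree is \emph{positive} if it is nonnegative on squares. We extend it complex-linearly, and then $|\ell(qq')|^2\leq\ell(q\bar q)\,\ell(q'\bar q')$. The cone of sums of squares is closed. So a form is a sum of squares if every positive functional is nonnegative on it.

\paragraph{Extension}
We use the following case of the Ohsawa--Takegoshi theorem~\cite{OT87}. Let $\varphi$ be psh on the unit ball of a Hermitian norm on $\CC^n$. A holomorphic function on the intersection of the ball with a complex line through $0$ extends holomorphically to the ball, with its norm in $L^2(e^{-\varphi})$ multiplied by at most a constant depending only on $n$.

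For a weight that is invariant under the circle action, the homogeneous components of a function are orthogonal. Keeping only the component of degree $d$ gives the following.

\begin{lemma}\label{lem:OT}
Let $\psi$ be psh on $\CC^n$ with $\psi(\lambda z)=\psi(z)+d\log|\lambda|$, and let $\psi(z_0)>-\infty$. Fix any Hermitian norm on $\CC^n$. There is a complex form $q$ of degree $d$ such that $|q(z_0)|=e^{\psi(z_0)}$ and the mean of $|q|^2e^{-2\psi}$ over the unit sphere of that norm is at most $C$.
\end{lemma}

\paragraph{Division}
Skoda's theorem~\cite{Sko72} reads as follows. Let $\varphi$ be psh and let $e,g_1,\ldots,g_N$ be holomorphic on a pseudoconvex domain in $\CC^n$. Let $\nu=\min(n,N-1)$ and $\alpha>1$. If $I=\int|e|^2|g|^{-2(\alpha\nu+1)}e^{-\varphi}$ is finite, then $e=\sum_ig_i\eta_i$ with holomorphic $\eta_i$ satisfying $\int|\eta|^2|g|^{-2\alpha\nu}e^{-\varphi}\leq\frac{\alpha}{\alpha-1}I$. We apply this on the unit ball with $\alpha\nu=n+1$, and again take homogeneous components.

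\begin{lemma}\label{lem:skoda}
Let $g$ be a system without common zeros in $\CC^n\setminus\{0\}$, and let $e$ be a complex form. Let $\Theta$ be a product of nonnegative powers of the norms of such systems, chosen so that $|e|^2|g|^{-2(n+2)}\Theta^{-1}$ is invariant under scaling. Then $e=\sum_ig_i\eta_i$ for complex forms $\eta_i$ of degree $\deg e-\deg g$ with
\[
\int\frac{\sum_i|\eta_i|^2}{|g|^{2(n+1)}\,\Theta}\,d\mu\leq(n+1)\int\frac{|e|^2}{|g|^{2(n+2)}\,\Theta}\,d\mu .
\]
\end{lemma}

\section{Sums of squares}\label{sec:sos}

We first build systems concentrated near a given point of $\Sp$. Sections~\ref{sec:iso} and~\ref{sec:dom} use them to carry out the second and third steps of the outline, and Section~\ref{sec:proofs} combines the three steps.

\subsection{Localized systems}

\begin{lemma}\label{lem:weight}
For $a\in\Sp$ and $L\geq1$ there is a psh function $\psi$ on $\CC^n$, with $\psi(\lambda z)=\psi(z)+d\log|\lambda|$, such that
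\[
\psi\leq d\,\Phi-c\,(D(a,\cdot)/L)^{1/2}+C\ \text{ everywhere},\qquad\psi\geq d\,\Phi-C\ \text{ where }D(a,\cdot)\leq L .
\]
\end{lemma}

\begin{proof}
If $L\geq cd$, take $\psi=d\,\Phi$. Otherwise we work in the chart $w\mapsto a+w$, and write $u=u_a$, $\tau=\tau_a$ and $|\cdot|_R=|\cdot|_{a,R}$. We claim that there is a constant $A\geq1$ such that, for $1\leq R\leq cd$,
\begin{equation}\label{eq:band}
u(w)\geq R\,|\im w|_R/A\qquad\text{if }|w|_R\leq1 .
\end{equation}
Let $\lambda=A/|\im w|_R\geq1$. By~\eqref{eq:ell}, $\tau(\lambda\im w)\gtrsim A^{c_0}R$, while $\tau(\re w)\lesssim R$. For large $A$, Lemma~\ref{lem:tau}(c) gives $u(\re w+i\lambda\im w)\geq R$. Now~\eqref{eq:band} follows from Lemma~\ref{lem:tau}(a).

Put $\varepsilon=1/(2A)$, and consider the pluriharmonic function
\[
b_R(w)=\varepsilon R\,\bigl(|\im w|_R^2-|\re w|_R^2\bigr).
\]
By~\eqref{eq:band}, $b_R\leq u$ on the unit ball of $|\cdot|_R$, and $b_R\leq u-\varepsilon R$ on its boundary. Define $\chi_R=\max(u-\varepsilon R/2,\,b_R)$ on this ball and $\chi_R=u-\varepsilon R/2$ outside it. Then $\chi_R$ is psh by Lemma~\ref{lem:psh}, and $\chi_R\leq u$. We have $\chi_R=u-\varepsilon R/2$ where $\tau\geq CR$. If $\tau(w)\leq L\leq cR$, then $|w|_R\lesssim L/R$, and so $u(w)-\chi_R(w)\lesssim L$.

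Let $R$ run over the powers of two in $[CL,cd]$. Put $\eta_R=c(LR)^{-1/2}$, with $c$ so small that $\sum\eta_R\leq1/L$. The function $u+\sum\eta_R(\chi_R-u)$ is a convex combination of psh functions, and it differs from $u$ by a constant outside a compact set. So it extends homogeneously to a psh function $\psi$ on $\CC^n$. The lower bound on $\psi$ follows from $L\sum\eta_R\leq1$. For the upper bound we may assume that $D(a,\cdot)\geq CL$, and keep only the term with the largest $R$ for which $\tau\geq CR$.
\end{proof}

\begin{lemma}\label{lem:local}
For $a\in\Sp$ and $L\geq1$ there is a system $g_{a,L}$ of degree $d$ such that $|g_{a,L}|^2\geq\Psi^{2d}$ where $D(a,\cdot)\leq L$, and
\[
|g_{a,L}(y)|^2\lesssim L^C\exp\bigl(-c\,(D(a,y)/L)^{1/2}\bigr)\qquad(y\in\Sp).
\]
\end{lemma}

\begin{proof}
Write $D=D(a,\cdot)$, and take $\psi$ and $c$ from Lemma~\ref{lem:weight}. On complex forms of degree $d$ consider the norm
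\[
\|q\|^2=V_a^{-1}\int|q|^2\,\Psi^{-2d}\exp\bigl(c\,(D/L)^{1/2}\bigr)\,d\mu .
\]
It is invariant under conjugation, so it has an orthonormal basis $g$ of real forms. Then $|g(z)|^2=\max_q|q(z)|^2/\|q\|^2$.

Let $D(z)\leq L$. Apply Lemma~\ref{lem:OT} at $z$, with the Hermitian norm $(|\xi_a(\cdot)|^2+|\pi_a(\cdot)|_a^2)^{1/2}$. In our chart, the uniform measure on the sphere of this norm is a constant multiple of $V_a^{-1}(1+|w|_a^2)^{-n}dw$. By~\eqref{eq:wD} this is $\gtrsim V_a^{-1}D^{-C}d\mu$. Since $D^C\lesssim L^C\exp(c(D/L)^{1/2})$, we obtain $q$ with $|q(z)|\gtrsim\Psi(z)^d$ and $\|q\|^2\lesssim L^C$. Thus $|g(z)|^2\gtrsim L^{-C}\Psi(z)^{2d}$.

For $y\in\Sp$, apply~\eqref{eq:mean} with $\lambda=cD(y)^{-C}$. By Lemma~\ref{lem:D}(c,d), $D\approx D(y)$ on the domain of integration, and $V_a\lesssim D(y)^CV_y$. Hence $|g(y)|^2\lesssim D(y)^C\exp(-c'(D(y)/L)^{1/2})$ for some $c'>0$. A multiple $CL^Cg$ has both required properties.
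\end{proof}

We combine these systems in two ways. First we fix the point and sum over scales. Given any constant $C'$, let $\gamma_a$ be the union of the systems $L^{-B}g_{a,L}$ over the powers of two $L\leq4d$. If $B$ is large in terms of $n$ and $C'$, then
\begin{equation}\label{eq:gamma}
|\gamma_a(y)|^2\lesssim D(a,y)^{-C'}\quad(y\in\Sp),\qquad|\gamma_a(z)|^2\gtrsim D(a,z)^{-2B}\,\Psi(z)^{2d}\quad(z\neq0).
\end{equation}
Next we fix the scale and sum over points.

\begin{lemma}\label{lem:gL}
For $L\geq1$ there is a system $g_L$ of degree $d$ such that $|g_L|^2\geq\Psi^{2d}$ where $t\leq L$, and
\[
|g_L|^2\lesssim L^{C_2}\exp\bigl(-c\,(t/L)^{1/2}\bigr)\,\Psi^{2d}\quad\text{everywhere}.
\]
Here $C_2$ depends only on $n$.
\end{lemma}

\begin{proof}
Let $g_L$ be the union of the systems $g_{a,CL}$ for $a\in\cA$. The lower bound follows from~\eqref{eq:net}. For the upper bound put $k_a=\exp(-c(D(a,\cdot)/L)^{1/2})$, so that $|g_{a,CL}|^2\lesssim L^Ck_a^2$ on $\Sp$. By~\eqref{eq:BW} and Jensen's inequality,
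\[
\frac{|g_{a,CL}(z)|^2}{\Psi(z)^{2d}}\lesssim L^C\exp\Bigl(\int\log k_a\,d\omega_z\Bigr)\int k_a\,d\omega_z .
\]
If $z=a+w$ and $1\leq s\leq2$, then $\tau_a(w)\lesssim\tau_a(\re w+s\im w)+\tau_a(\re w-s\im w)$. So $D(a,\cdot)\gtrsim D(a,z)\gtrsim t(z)$ on a set of $\omega_z$-measure at least $c$. The same is clear if $\xi_a(z)=0$. Hence the exponential factor is at most $\exp(-c(t/L)^{1/2})$. Finally $\sum_ak_a\lesssim L^C$ on $\Sp$, by~\eqref{eq:sum}.
\end{proof}

\subsection{A nearly isotropic system}\label{sec:iso}

\begin{proposition}\label{prop:iso}
There is a system $\hat g$ of degree $d$, and a constant $C_3$ depending only on $n$, such that
\[
(1+t)^{-C_3}\,\Psi^{2d}\lesssim|\hat g|^2\lesssim\Psi^{2d}\qquad\text{and}\qquad|\hat g\cdot\hat g|\lesssim(1+t)^{-1}|\hat g|^2 .
\]
\end{proposition}

\begin{proof}
We average $g_L$ over small random changes of variables. This causes cancellation in $g_L\cdot g_L$ but not in $|g_L|^2$. Constants $A$, $L_0$ and $B$, depending only on $n$, will be chosen in that order, and we take $d_0$ large compared with them. Let $L$ run over the powers of two in $[L_0,4d]$. Put
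\[
\sigma=\sigma_L=(A\log L)^{1/2},\qquad Y=I+(\sigma/d)Z,
\]
where $Z$ is a real $n\times n$ matrix with independent standard Gaussian entries. Let $|Z|$ be its Frobenius norm. Define
\[
Q_L(z)=\EE\,(g_L\cdot g_L)(Yz),\qquad K_L(z)=\EE\,|g_L(Yz)|^2,\qquad E_L(z)=\EE\,\Psi(Yz)^{2d}.
\]
Averaging Gram matrices shows that there is a system $\tilde g_L$ with $\tilde g_L\cdot\tilde g_L=Q_L$ and $|\tilde g_L|^2=K_L$.

\emph{Size.} By their definitions, $\Psi$ and $\Psi_0$ increase under $Y$ by a factor of at most $1+C\sigma|Z|/d$. The same holds for $Y^{-1}$ if $\sigma|Z|\leq cd$. Hence
\[
\Psi(Yz)^{2d}\leq e^{C\sigma|Z|}\,\Psi(z)^{2d},\qquad|t(Yz)-t(z)|\lesssim\sigma|Z| .
\]
By Lemma~\ref{lem:gL} there is $C_A$, depending on $n$ and $A$, with
\begin{equation}\label{eq:Kup}
|Q_L|\leq K_L\lesssim L^{C_A}\exp\bigl(-c\,(t/L)^{1/2}\bigr)\,\Psi^{2d}.
\end{equation}
The event $|Z|\leq1/\sigma$ shows that $E_L\gtrsim\sigma^{-n^2}\Psi^{2d}$. Call $Z$ \emph{typical} if $|Z|\leq L^{1/4}$. Atypical $Z$ contribute $O(e^{-c\sqrt L})\Psi^{2d}$ to $E_L$. If $Z$ is typical and $t(z)\leq L/2$, then $t(Yz)\leq L$. So, for large $L_0$,
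\begin{equation}\label{eq:Klow}
E_L\geq L^{-1}\Psi^{2d}\ \text{ everywhere},\qquad K_L\geq\tfrac12E_L\ \text{ where }t\leq L/2 .
\end{equation}

\emph{Cancellation.} We claim that, if $A$ is large, then
\begin{equation}\label{eq:cancel}
|Q_L|\lesssim L^{-2}E_L\qquad\text{where }t\geq L^{1/2}.
\end{equation}
Write $z=y+iv$, where $y$ is a foot. Let $\lambda=\varepsilon\sigma^2/t$, for a small constant $\varepsilon$ independent of $A$. We have $\lambda\leq\frac12$ if $L_0$ is large, and $\lambda|v|\lesssim\varepsilon\sigma^2/d$ is small. Put $z'=y+i(1-\lambda)v$, and let $N$ be the matrix of $x\mapsto\xi_y(x)v$. Then $N^2=0$ and $(I+\zeta N)z'=z'+\zeta v$. Let $\phi$ be the Gaussian density of $Y$. For real $\zeta$, a change of variables gives
\[
Q_L(z'+\zeta v)=\int(g_L\cdot g_L)(Yz')\,\phi(Y-\zeta YN)\,dY .
\]
Both sides are holomorphic for $|\zeta|<2\lambda$, so we may take $\zeta=i\lambda$. The left side is then $Q_L(z)$, and
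\[
|\phi(Y-i\lambda YN)|=\phi(Y)\exp\Bigl(\frac{d^2\lambda^2|YN|^2}{2\sigma^2}\Bigr)\leq\phi(Y)\exp\bigl(C\varepsilon^2\sigma^2(1+\sigma|Z|/d)^2\bigr).
\]
Since $\sigma^2/d$ is small and $\Psi(z')\leq\Psi(z)$, atypical $Z$ contribute $O(e^{-c\sqrt L})\Psi(z)^{2d}$. By~\eqref{eq:Klow} this is negligible.

Let $Z$ be typical. The function $\zeta\mapsto d\,\Phi(Y(y+\zeta v))-d\,\Phi(y+\zeta v)$ is harmonic in the upper half-plane, and is bounded by $C\sigma L^{1/4}$. Its values at $i$ and $i(1-\lambda)$ therefore differ by at most $C\lambda\sigma L^{1/4}\leq c_0\lambda t/2$. By Lemma~\ref{lem:tau}(e), $d\,\Phi(z)-d\,\Phi(z')\geq c_0\lambda t$. It follows that
\[
\Psi(Yz')^{2d}\leq e^{-c_0\lambda t}\,\Psi(Yz)^{2d}=e^{-c_0\varepsilon\sigma^2}\,\Psi(Yz)^{2d}.
\]
So typical $Z$ contribute at most $CL^{C_2}\exp(C\varepsilon^2\sigma^2-c_0\varepsilon\sigma^2)E_L(z)$. Choosing $\varepsilon$ small and then $A$ large proves~\eqref{eq:cancel}.

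\emph{Summing over scales.} Let $B=2C_A+2$, and let $\hat g$ be the union of the systems $L^{-B/2}\tilde g_L$. By~\eqref{eq:Kup}, $|\hat g|^2\lesssim\Psi^{2d}$. Given $z$, let $L_*$ be the smallest of our scales with $L_*\geq2t$. Then $L_*\approx1+t$, and by~\eqref{eq:Klow},
\[
|\hat g|^2\gtrsim L_*^{-B}E_{L_*}\gtrsim(1+t)^{-B-1}\,\Psi^{2d}.
\]
It remains to bound $\sum_LL^{-B}|Q_L|$ by $Ct^{-1}|\hat g|^2$ when $t$ is large. By~\eqref{eq:Kup}, the terms with $L>t^2$ or $L<t/\log^3t$ contribute $O(t^{-B-2})\Psi^{2d}$, which is acceptable. For the other terms we use~\eqref{eq:cancel}. If $L\geq L_*$, then $|Q_L|\lesssim t^{-2}K_L$ by~\eqref{eq:Klow}. If $t/\log^3t\leq L<L_*$, then $\sigma_L\leq\sigma_{L_*}\lesssim\sigma_L$, and comparing Gaussian densities gives $E_L\lesssim E_{L_*}$. These terms contribute at most $Ct^{-2}(\log t)^CL_*^{-B}E_{L_*}$ in total, which is again acceptable.
\end{proof}

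\subsection{Absorbing small forms}\label{sec:dom}

From now on let $r=3n+5$.

\begin{proposition}\label{prop:dom}
There is a constant $C_4$, depending only on $n$, with the following property. Let $g$ be a system of degree $d$ with $0<|g|^2\leq\Lambda\Psi^{2d}$ on $\CC^n\setminus\{0\}$. Let $s>r$, and let $\ell$ be a positive functional on forms of degree $2sd$. Then there is a sum of squares $S$ of degree $2rd$, with $S\leq p^r$ on $\RR^n$, such that every form $e$ of degree $2sd$ satisfies
\[
|\ell(e)|\leq C_\Lambda\,(n+1)^s\;\sup_{z\neq0}\frac{(1+t(z))^{C_4}|e(z)|}{|g(z)|^{2s}}\;\;\ell\bigl((g\cdot g)^{s-r}S\bigr).
\]
Here $C_\Lambda$ depends only on $n$ and $\Lambda$.
\end{proposition}

\begin{proof}
Implied constants in this proof may depend on $\Lambda$, but exponents do not, and nothing depends on $s$. We may assume that the supremum equals $1$. Put $G=g\cdot g$. Take the systems $\gamma_a$ from~\eqref{eq:gamma}, for $a\in\cA$ and a constant $C'$ to be fixed shortly.

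\emph{Local masses.} On forms of degree $2(r-1)d$ define positive functionals
\[
\ell_a(q)=\ell\bigl(G^{s-r}(\gamma_a\cdot\gamma_a)\,q\bigr).
\]
Let $M_a=\ell_a(S_a)$ be the maximum of $\ell_a$ over the sums of squares that are at most $D(a,\cdot)^{C_1}$ on $\Sp$. Put $M=\sum_aM_a$. If $C'\geq2C_1$, then by~\eqref{eq:sum} the form $S=c\sum_a(\gamma_a\cdot\gamma_a)S_a$ is at most $1$ on $\Sp$, and $\ell(G^{s-r}S)=cM$. So we must show that $|\ell(e)|\lesssim(n+1)^sM$.

\emph{A weight adapted to $\ell$.} Fix $\varepsilon>0$. For $b\in\cA$ put
\[
W_b=V_b^{-1}\sum_{a\in\cA}(M_a+\varepsilon)\,D(a,b)^{-C_1}.
\]
Then $\sum_bW_bV_b\lesssim M+\varepsilon|\cA|$. By Lemma~\ref{lem:D}, $W_{b'}\lesssim D(b,b')^{C''}W_b$, where $C''\geq C_1$ depends only on $n$. We now fix $C'=C''+C_1$ and define
\[
\Omega(z)=\sum_{b\in\cA}W_b^{-1}|\gamma_b(z)|^2 .
\]
For $b\in\cA$ and $y\in\Sp$, the bounds~\eqref{eq:gamma} and~\eqref{eq:sum} give $\Omega(y)\lesssim W_b^{-1}D(b,y)^{C''}$. Suppose that $D(b,y)\lesssim1$, and let $w\in T_y^\CC$ with $|w|_y\leq1$. Then $D(b,y+\re w+\sigma\im w)\lesssim1+|\sigma|$ for real $\sigma$, so~\eqref{eq:BW} yields
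\begin{equation}\label{eq:Omega}
\Omega(y+w)\lesssim W_b^{-1}\,\Psi(y+w)^{2d}.
\end{equation}

\emph{Division.} Let $\Gamma$ be the system of all products $\gamma_{a,i}\gamma_{a,i'}$ of two entries of the same $\gamma_a$. Then $|\Gamma|^2=\sum_a|\gamma_a|^4$. By~\eqref{eq:gamma}, \eqref{eq:net}, \eqref{eq:sum} and~\eqref{eq:BW},
\[
(1+t)^{-C}\Psi^{4d}\lesssim|\Gamma|^2\lesssim\Psi^{4d}.
\]
Use Lemma~\ref{lem:skoda} to divide $e$ once by $\Gamma$, and then to divide all the quotients $2s-r-1$ times by $g$. This gives
\[
e=\sum_{a,i,i',I,J}\gamma_{a,i}\,\gamma_{a,i'}\,g^Ig^J\,\eta_{a,i,i',I,J}.
\]
Here $I$ and $J$ are sequences of indices of lengths $s-1$ and $s-r$, the form $g^I$ is the corresponding product, and each $\eta$ has degree $(r-1)d$. With the weights displayed below, which are invariant under scaling because $r=3n+5$, the estimate is
\begin{equation}\label{eq:div}
\mathcal I:=\int\frac{\sum|\eta|^2}{|g|^{2(n+1)}|\Gamma|^{2(n+1)}\,\Omega}\,d\mu\ \leq\ (n+1)^{2s}\int\frac{|e|^2}{|g|^{2(2s-2n-5)}|\Gamma|^{2(n+2)}\,\Omega}\,d\mu .
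\end{equation}
Given $z$, choose $b\in\cA$ with $D(b,z)\lesssim1+t$. Then $\Omega(z)\gtrsim W_b^{-1}(1+t)^{-C}\Psi^{2d}$. So the integrand on the right of~\eqref{eq:div} is $\lesssim(1+t)^{C-2C_4}W_b$. If $C_4$ is large, this is $\lesssim W_bD(b,z)^{-C_1}$. Summing over $b$ and using~\eqref{eq:sum}, we get
\[
\mathcal I\lesssim(n+1)^{2s}(M+\varepsilon|\cA|).
\]

\emph{Applying $\ell$.} Put $\rho_{a,i,I}=\sum_{i',J}\gamma_{a,i'}\,g^J\eta_{a,i,i',I,J}$. By the Cauchy--Schwarz inequality for $\ell$,
\[
|\ell(e)|^2\leq\sum_{a,i,I}\ell\bigl((\gamma_{a,i}\,g^I)^2\bigr)\ \sum_{a,i,I}\ell(\rho_{a,i,I}\,\bar\rho_{a,i,I}).
\]
The first factor equals $\sum_a\ell_a(G^{r-1})$, which is $\lesssim M$. By Lagrange's identity,
\[
(\gamma_a\cdot\gamma_a)\,G^{s-r}\sum_{i',J}\eta_{a,i,i',I,J}\,\bar\eta_{a,i,i',I,J}-\rho_{a,i,I}\,\bar\rho_{a,i,I}
\]
is a sum of squares. Hence the second factor is at most $\sum_a\ell_a(N_a)$, where $N_a$ is the sum of the forms $\eta\bar\eta$ whose first index is $a$.

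By the definition of $M_a$, there is $y\in\Sp$ with $\ell_a(N_a)\leq M_aD(a,y)^{-C_1}N_a(y)$. Choose $b\in\cA$ with $D(b,y)\lesssim1$. Then $M_aD(a,y)^{-C_1}V_y^{-1}\lesssim W_b$. By~\eqref{eq:mean} with $\lambda=1$, and by~\eqref{eq:Omega},
\[
\ell_a(N_a)\lesssim\int\frac{\sum_{i,i',I,J}|\eta_{a,i,i',I,J}|^2}{\Psi^{2d(3n+3)}\,\Omega}\,d\mu .
\]
Since $|g|^{2(n+1)}|\Gamma|^{2(n+1)}\lesssim\Psi^{2d(3n+3)}$, the sum over $a$ is $\lesssim\mathcal I$. Thus $|\ell(e)|^2\lesssim(n+1)^{2s}M(M+\varepsilon|\cA|)$. Let $\varepsilon\to0$.
\end{proof}

\subsection{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
It suffices to find an odd integer $j$, an integer $s_0$ and a number $\delta>0$, all depending only on $n$, such that $P=p^j$ satisfies the following for $s\in\{s_0,s_0+1\}$:
\begin{equation}\label{eq:goal}
P^{s-1}(P+\delta E)\ \text{ is a sum of squares for every form $E$ of degree $\deg P$ with }|E|\leq P .
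\end{equation}
Indeed, $E=p^{j-1}e$ then gives the conclusion for $k=js_0-1$ and $k=j(s_0+1)-1$. These have opposite parities, and we can multiply by even powers of $p$. For the same reason we may first replace $p$ by a fixed odd power, and so assume that $\deg p\geq2d_0$.

The forms $p$ and $P$ define the same norm and the same function $\Psi$. In the rest of this proof, $2d$ is the degree of $P$ and $t$ is the height for $P$. The height for $p$ is then $t/j$.

\emph{Step 1: an approximation to $P$.} Let $T,A\geq1$ and $0<\delta\leq\frac12e^{-3T}$ be given. We claim that, for every odd $j$ that is large in terms of $n,T,A$ and $\delta$, there is a sum of squares $f$ of degree $2d$ such that
\begin{equation}\label{eq:f}
\begin{gathered}
|P|+|f|\leq C_A(1+t)^{-A}\Psi^{2d},\qquad|f-P|\leq\delta\,C_A(1+t)^{-A}\Psi^{2d},\\
f\leq2P\ \text{ on }\RR^n,\qquad|f|\geq\tfrac12e^{-3T}\Psi^{2d}\ \text{ where }t\leq T .
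\end{gathered}
\end{equation}
Here $C_A$ depends only on $n$ and $A$.

Lemma~\ref{lem:gL}, applied to $p$ with $L=1$, gives a sum of squares $q$ with $p\leq q\leq Cp$ on $\RR^n$. Choose a polynomial $\varphi$, of degree $i$ say, with $|x\varphi(x)^2-1|\leq\delta$ on $[1,C]$. For odd $j\geq2(2i+1)$ put
\[
f=p^{j-2i-1}\,q\,\bigl(p^i\varphi(q/p)\bigr)^2 .
\]
This is a sum of squares. The difference $f-P$ is $p^{j-2i-1}$ times a form that is bounded by $\delta p^{2i+1}$ on $\RR^n$. Let $\beta$ be the function of Proposition~\ref{prop:decay} for $p$. By~\eqref{eq:BW},
\[
|f-P|\leq\delta\beta^{j/2}\Psi^{2d},\qquad|P|=\beta^j\Psi^{2d}.
\]
We have $\beta^{j/2}\leq(1+t/j)^{-c_1j/2}$. This bound decreases with $j$, so it is at most $C_A(1+t)^{-A}$ once $j\geq2A/c_1$. If $j\geq T/t_1$, then also $\beta^j\geq e^{-3T}$ where $t\leq T$. This proves~\eqref{eq:f}.

\emph{Step 2: the choice of constants.} Let $\hat g$ be the system of Proposition~\ref{prop:iso} for $P$. Put $\theta=(4n+4)^{-4}$. Choose $T$, depending only on $n$, such that
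\[
|\hat g\cdot\hat g|\leq\theta(1+t)^{-1/2}|\hat g|^2\qquad\text{where }t\geq T .
\]
Take $f$ as in Step 1, with $A$ and $\delta$ still to be chosen. Let $g$ be the union of $\varepsilon\hat g$ and a system whose squares sum to $f$. Write
\[
F=\varepsilon^2\,\hat g\cdot\hat g,\qquad g\cdot g=f+F,\qquad H=|g|^2 .
\]
Then $|f|\leq H$. By the last bound in~\eqref{eq:f}, we can fix $\varepsilon>0$, depending only on $n$, such that
\begin{equation}\label{eq:H}
|F|\leq\theta(1+t)^{-1/2}H,\qquad(1+t)^{-C_3}\Psi^{2d}\lesssim H\lesssim\Psi^{2d}
\end{equation}
hold everywhere. The upper bound on $H$ uses~\eqref{eq:BW}. The constants in~\eqref{eq:H} do not depend on $A$, $\delta$ or $j$.

Let $s$ be large, and let $\ell$ be a positive functional on forms of degree $2sd$. Take $S$ from Proposition~\ref{prop:dom}, applied to $P$ and $g$. Then $|S|\leq\Psi^{2rd}$ on $\CC^n$. Put
\[
M=\ell\bigl((f+F)^{s-r}S\bigr)\geq0 .
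\]
Expand $(f+F)^{s-r}S=E_1+E_2$, where $E_2$ collects the terms that contain $F$ to a power greater than $s/4$. By~\eqref{eq:H},
\[
|E_2|\lesssim2^s\theta^{s/4}(1+t)^{C_3r-s/8}H^s .
\]
If $s/8\geq C_3r+C_4$, then Proposition~\ref{prop:dom} gives $|\ell(E_2)|\lesssim2^{-s}M$. We fix $s_0$, depending only on $n$, such that for $s\in\{s_0,s_0+1\}$,
\[
|\ell(E_2)|\leq M/2\qquad\text{and}\qquad\nu:=r+\lfloor s/4\rfloor<s/2 .
\]
Now fix $A=C_4+C_3(s_0+1)$. From here on, constants may depend on $s_0$ and $A$, but not on $\delta$ or $j$. By Proposition~\ref{prop:dom} and~\eqref{eq:H}, every form $e'$ of degree $2sd$ satisfies
\begin{equation}\label{eq:absorb}
|\ell(e')|\lesssim M\,\sup_{z\neq0}\frac{(1+t)^A|e'|}{\Psi^{2sd}} .
\end{equation}

\emph{Step 3: conclusion.} We have $E_1=f^{s-\nu}R$, for a form $R$ of degree $2\nu d$ with $|R|\lesssim\Psi^{2\nu d}$. The functional $\ell(f^{s-2\nu}\,\cdot\,)$ is positive, because $f$ is a sum of squares. Therefore
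\[
M^2/4\leq\ell(E_1)^2\leq\ell(f^s)\,\ell(f^{s-2\nu}R^2)\lesssim\ell(f^s)\,M .
\]
The last step uses~\eqref{eq:absorb}, \eqref{eq:f} and $s-2\nu\geq1$. Hence $\ell(f^s)\geq cM$.

Let $|E|\leq P$ on $\RR^n$, so that $|E|\leq\Psi^{2d}$ on $\CC^n$. By~\eqref{eq:absorb} and~\eqref{eq:f},
\[
|\ell(P^s-f^s)|\lesssim\delta M,\qquad|\ell(P^{s-1}E)|\lesssim M .
\]
It follows that
\[
\ell\bigl(P^{s-1}(P+\delta E)\bigr)\geq(c-C\delta)M .
\]
Choose $\delta$, depending only on $n$, so small that $c-C\delta\geq0$, and then choose $j$ as in Step 1. Since $\ell$ was an arbitrary positive functional, \eqref{eq:goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $p(v)=0$, then convexity gives $p(x+v)\leq(1-\varepsilon)p(x/(1-\varepsilon))$ for $0<\varepsilon<1$. Letting $\varepsilon\to0$, and arguing in the same way with $-v$, we get $p(x+v)=p(x)$. So, after a linear change of variables, $p$ is a convex positive definite form in at most $n$ variables. The case of at most one variable is trivial. Otherwise apply Proposition~\ref{prop:core} with $e=0$.
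\end{proof}

The passage from Proposition~\ref{prop:core} to a quadratic rate uses Chebyshev polynomials, in the manner of the univariate arguments of Stengle~\cite{Ste96} and of Henrion and Safey El Din~\cite{HS26}. It works here because the proposition applies to all powers of $p$ with the same constants.

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
We may assume that $n\geq2$ and $f_{\max}>f_{\min}$. Put
\[
x=\frac{f_{\max}+f_{\min}-2f/p}{f_{\max}-f_{\min}}\in[-1,1].
\]
Decreasing $\delta$ in Proposition~\ref{prop:core}, write $1/\delta=\cosh\alpha$ with $\alpha\geq4$. Let $i\geq2$ be even, and let $T_i$ be the Chebyshev polynomial of degree $i$. The form $p^iT_i(x)$ is bounded in absolute value by the convex form $p^i$. By the proposition,
\[
p^{i(k_0+1)}\bigl(\cosh\alpha-T_i(x)\bigr)
\]
is a sum of squares.

Let $x_0=\cosh(\alpha/i)$, so that $T_i(x_0)=\cosh\alpha$, and let $\lambda=T_i'(x_0)>0$. The tangent to $T_i$ at $x_0$ lies below $T_i$ on $[1,\infty)$, by convexity. On $(-\infty,1]$ we have $T_i\geq-1$, while the tangent is at most
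\[
\cosh\alpha-i\sinh\alpha\,\tanh(\alpha/2i)\leq-1,
\]
because $i\tanh(\alpha/2i)\geq2\tanh1>\coth2\geq\coth(\alpha/2)$. So
\[
\lambda(x_0-x)=\bigl(\cosh\alpha-T_i(x)\bigr)+\varphi(x),
\]
where $\varphi$ is a nonnegative univariate polynomial of degree $i$, and hence a sum of squares. Therefore $p^{i(k_0+1)}(x_0-x)$ is a sum of squares. Equivalently, $p^{i(k_0+1)-1}(f-\gamma_ip)$ is a sum of squares, where
\[
\gamma_i=f_{\min}-\tfrac12(x_0-1)(f_{\max}-f_{\min}),\qquad x_0-1\lesssim i^{-2}.
\]
Given a large $k$, take the largest even $i$ with $(i+1)(k_0+1)\leq k$. Then $i\gtrsim k$. Multiply by the missing power of $p$, whose exponent exceeds $k_0$ and which is therefore a sum of squares. Adding $(\gamma_i-\gamma)p^{k+1}$ completes the proof.
\end{proof}

\section{Discussion}\label{sec:discussion}

Several questions remain open.

\paragraph{The size of the exponent}
We have not tracked the dependence on $n$, and the value of $k(n)$ that the proof produces is very large. In the other direction, the example in~\cite{Sau21} shows that the first power is not enough when $n\geq272$.

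\begin{problem}
Determine the growth of the least admissible $k(n)$. Is it bounded by a polynomial in $n$?
\end{problem}

\paragraph{The first power in few variables}
Our argument does not decide whether convex ternary forms are themselves sums of squares. One reason for passing to a power is that the decay $(1+t)^{-c_1}$ of Proposition~\ref{prop:decay} has to overcome the loss $(1+t)^{C_4}$ of Proposition~\ref{prop:dom}. Reaching the first power by this method would require sharp exponents in both places.

\begin{problem}
Is every convex ternary form a sum of squares? Is this true at least in all sufficiently large degrees?
\end{problem}

\paragraph{Large degree}
The extreme cases for Theorem~\ref{thm:main} may well have small degree, in which case a much smaller exponent would suffice as the degree grows.

\begin{problem}
Fix $n$. Is the cube of every convex form of sufficiently large degree in $n$ variables a sum of squares?
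\end{problem}

\end{document}
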